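\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\EE{{\mathbb E}}
\def\GG{{\mathbb G}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\Acal{{\mathcal A}}
\def\Pcal{{\mathcal P}}
\def\Xcal{{\mathcal X}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Boundary Cycles for the Top Chern Class]{Boundary Cycles for the Top Chern Class\\
of the Hodge Bundle in All Torus Ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the formula $\lambda_g=(-1)^g\zeta(1-2g)\,\delta_g$ of Ekedahl and van der Geer from torus rank one to all torus ranks. We deduce that on every toroidal compactification of $\Acal_g$ the class $\lambda_g$ is rationally equivalent to an effective boundary cycle. We also show that $\lambda_g$ and the class of the zero section are piecewise polynomial.
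\end{abstract}

\maketitle

\section{Introduction}

The discriminant shows that the Hodge class on the compactified moduli space of elliptic curves is a positive multiple of the cusp: $12\lambda=\delta$. For the top Chern class $\lambda_g=c_g(\EE)$ of the Hodge bundle on the moduli stack $\Acal_g$ of principally polarized abelian varieties, Ekedahl and van der Geer \cite{E-vdG} proved that
\begin{equation}\label{EG}
\lambda_g=(-1)^g\zeta(1-2g)\,\delta_g .
\end{equation}
This holds in the Chow group of the partial compactification $\Acal_g'$ by degenerations of torus rank $\le1$, and $\delta_g$ is the class of the locus of products $\GG_m\times B$. Our aim is to remove the bound on the torus rank. The resulting formula has only positive terms. Chow groups are taken with rational coefficients; limits and integrals are taken in the real span of finitely many classes.

Fix $\ell\ge3$ and let $A_g$ be the complex moduli space with symplectic level-$\ell$ structure. By a \emph{model} we mean a smooth projective toroidal compactification whose boundary has simple normal crossings. Its strata $O_\sigma$ are indexed by cones $\sigma$, taken modulo the arithmetic group. Over $O_\sigma$ the semi-abelian variety is an extension of a principally polarized abelian variety $B$ by a torus with character group $X_\sigma$, and is given by a homomorphism $c\colon X_\sigma\to B$. The rank $r=r(\sigma)$ of $X_\sigma$ is called the rank of $\sigma$. For $0\ne x\in X_\sigma$ we put
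$$
K_{\sigma,x}=\text{the closure of }\{c(x)=0\}\subset O_\sigma .
$$
This is the locus where the $\GG_m$-extension defined by $x$ is trivial.

The monodromy around a boundary divisor $D_\rho\supset O_\sigma$ is a positive semi-definite form $Q_\rho\colon X_\sigma\to X_\sigma^\vee$, and these forms span $\sigma$. Let $\sigma^\circ$ be the relative interior of $\sigma$. Suppose that $\dim\sigma=r>0$. Then $K_{\sigma,x}$ has codimension $g$, and we shall see that
$$
\delta_\sigma(x)=\lim_{N\to\infty}N^{-2(g-r)}[K_{\sigma,Nx}]
$$
exists and is a homogeneous polynomial of degree $2(g-r)$ in $x$. For $x\in X_\sigma\otimes\RR$ we put
$$
J_\sigma(x)=\bigl|\det(Q_\rho x)_{\rho\in\sigma}\bigr|,\qquad
w_\sigma(x)=J_\sigma(x)\sum_{v\in X_\sigma^\vee\cap\,\sigma^\circ x}e^{-2\pi\langle v,x\rangle}.
$$
The pair $(\sigma,x)$ is called \emph{regular} if $\dim\sigma=r(\sigma)>0$ and $J_\sigma(x)\neq0$. Our result is the following.

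\begin{theorem}\label{main}
In the Chow group of every model of $A_g$ we have
$$
\lambda_g=\sum_{\dim\sigma=r(\sigma)>0}\ \int_{X_\sigma\otimes\RR}w_\sigma(x)\,\delta_\sigma(x)\,dx ,
$$
where $dx$ gives $X_\sigma$ covolume $1$. The integrals converge absolutely.
\end{theorem}

\begin{theorem}\label{eff}
On every model of $A_g$ the class $\lambda_g$ is a finite combination, with positive rational coefficients, of classes $[K_{\sigma,x}]$ with $(\sigma,x)$ regular. On every toroidal compactification of $\Acal_g$, over any field, $\lambda_g$ is rationally equivalent to an effective $\QQ$-cycle supported on the boundary.
\end{theorem}

\begin{example}\label{ex}
Over $\Acal'_g$ only the rays $\rho$ of rank $1$ contribute. There $J_\rho(x)=\ell|x|$ and $\delta_\rho(x)=x^{2g-2}[K_{\rho,1}]$, while $\ell\sum_\rho[K_{\rho,1}]$ is the pull back of $\delta_g$. Since
$$
\int_\RR\frac{|x|^{2g-1}\,dx}{e^{2\pi|x|}-1}=\frac{2\,\Gamma(2g)\zeta(2g)}{(2\pi)^{2g}}=(-1)^g\zeta(1-2g),
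$$
Theorem \ref{main} restricts to \eqref{EG}. On the Delaunay--Voronoi compactification of $\Acal_2$, let $\sigma_2$ be the class of the stratum of codimension $2$. The theorem reads
$\lambda_2=\frac1{120}(\delta_2+\frac16\sigma_2)+\frac1{144}\sigma_2$.
This is van der Geer's relation $120\lambda_2=\delta_2+\sigma_2$.
\end{example}

Formulas on the Delaunay--Voronoi compactification for $g\le3$ are in \cite{vdG}. It is also shown there that in characteristic $p$ the complete locus of $p$-rank zero represents a multiple of $\lambda_g$. In characteristic zero $\Acal_g$ has no complete subvariety of codimension $g$ if $g\ge3$ \cite{K-S}. The problem of finding a representing cycle was taken up by Grushevsky and Zakharov \cite{G-Z} through the zero section of the universal abelian variety $\Xcal_g$. Their formula for its class in torus rank $\le1$ was established by Bae, Feusi, Iribar L\'opez and Molcho \cite{BFIM}. We need a statement for all ranks.

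\begin{theorem}\label{pp}
On every model of $\Xcal_g$ the class of the closure of the zero section is a polynomial in the theta class whose coefficients are piecewise polynomials. On every model of $A_g$ the class $\lambda_g$ is a piecewise polynomial.
\end{theorem}

The first assertion is Conjecture 2 of \cite{BFIM} for these compactifications. The second, averaged over $\Sp_{2g}(\ZZ/\ell)$, gives Conjecture D of Canning, Molcho, Oprea and Pandharipande \cite{CMOP}. Its analogue for curves is in \cite{MPS}.

We prove Theorem \ref{pp} by showing that push forward under multiplication by $p$ contracts boundary classes $p$-adically, up to the cycles $K_{\sigma,x}$. The use of invariance under this operator is borrowed from the theory of the polylogarithm, cf.\ \cite{BKL}. For Theorem \ref{main} we degenerate the loci of abelian varieties that receive a map from a fixed elliptic curve, and identify their limit by means of Hecke operators. These loci are fibres of the Noether--Lefschetz cycles whose cohomological modularity is the subject of \cite{GLS} and \cite{GGI}; we do not use modularity. We end the paper with the proof of Theorem \ref{eff}.

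\section{Cycles in the boundary}

We also need models of the fibre powers $\Xcal_g^m$ over $A_g$, for $m\le2$. We assume familiarity with their construction (\cite[Ch.~III, IV, VI.1]{F-C}, \cite{P}) and recall what we use.

A stratum $O_\sigma$, with closure $V_\sigma$, comes with an extension $0\to X_\sigma\to\tilde X_\sigma\to\ZZ^m\to0$. Put $h=g-r(\sigma)$ and let $\Pcal$ be the Poincar\'e bundle. Near $O_\sigma$ a point $(A,u_1,\dots,u_m)$ is described by $B\in A_h$, a homomorphism $c\colon\tilde X_\sigma\to B$, and symmetric bimultiplicative periods
$$
0\neq q(x,y)\in\Pcal^{-1}_{c(x),c(y)}\qquad(x\in\tilde X_\sigma,\ y\in X_\sigma).
$$
They vanish to order $Q_\rho(x,y)$ along $D_\rho$, and they are functions where $c(x)=0$. For $a\in\ZZ^m$ we have
\begin{equation}\label{zero}
\textstyle\sum a_ju_j=0\iff c(x)=0\text{ and }q(x,\cdot)=1\text{ for some lift }x\in\tilde X_\sigma\text{ of }a,
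\end{equation}
and this lift is unique. Up to isogeny, $O_\sigma$ is a torus torsor over $\Hom(\tilde X_\sigma,\Xcal_h)$, with coordinates the periods that have order $0$ along all $D_\rho\supset O_\sigma$. For $\tau\supset\sigma$ there is a surjection $\tilde X_\tau\to\tilde X_\sigma$.

The maps we consider are projections, isogenies, Hecke maps and the maps $c(x)\colon O_\sigma\to\Xcal_h$ for $x\ne0$. After refining the source they extend to morphisms that send strata smoothly onto strata. Call a cycle \emph{transversal} if it meets every stratum properly. The pull back of a transversal cycle is thus the closure of its pull back over the interior. The closures of the zero section, of $\Xcal_g[N]$ and of the diagonal are transversal as soon as the corresponding loci $\{Q:Qx=0\}$ are unions of cones.

Let $\tilde\sigma$ be the cone of real symmetric forms on $\tilde X_\sigma$ whose restriction to $\tilde X_\sigma\times X_\sigma$ lies in $\sigma$. Elements of $\mathsf S_\sigma=\Sym(\Sym^2\tilde X_\sigma)$ are polynomial functions on it. A \emph{piecewise polynomial} is a compatible system of rational polynomials on the cones $\tilde\sigma$. For $p\nmid\ell$ it is \emph{$p$-integral} if these come from $\mathsf S_\sigma\otimes\ZZ_{(p)}$. A piecewise linear function defines a $\QQ$-line bundle: where the function is $\sum x_iy_i$ the bundle is $\bigotimes\Pcal^{-1}_{c(x_i),c(y_i)}$. Piecewise polynomials define Chow classes, compatibly with pull back. For $m=0$ these are the usual ones \cite{MPS}, and for $m=1$ we have adjoined the theta class. Let $t_\sigma$ be the product of the coordinates of $\sigma$, extended by zero outside the star of $\sigma$; it represents $V_\sigma$. A piecewise polynomial $P$ on the star defines a class on $V_\sigma$ with push forward $t_\sigma P$. We note three facts.

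\smallskip
(P1) For $\alpha\in\mathsf S_\sigma\otimes\QQ$ let $\hat\alpha$ be any piecewise polynomial on the star of $\sigma$ that equals $\alpha$ on the cones $\tau\supset\sigma$ of rank $r(\sigma)$. Over $A_h$ its class is obtained by replacing each $xy$ by $-c_1(\Pcal_{c(x),c(y)})$. Every $t_\sigma P$ can be written as $t_\sigma\hat\alpha+\sum_{\tau\supsetneq\sigma}t_\tau P_\tau$, with $p$-integral terms if $P$ is $p$-integral. Indeed, the cones are smooth, so we can extend linear functions ray by ray and then correct cone by cone.

(P2) Under a refinement, piecewise polynomials push forward to piecewise polynomials by Brion's formula \cite{Br}. This preserves $p$-integrality and does not change $P$ on a cone where it is already a polynomial.

(P3) Let $f$ extend an isogeny or a Hecke map, with $f(O_\tau)=O_\sigma$. Then
$$
f_*(t_\tau f^*P)=\deg(V_\tau/V_\sigma)\,t_\sigma P,
$$
where the degree is $0$ if $\dim\tau<\dim\sigma$. By (P1) and descending induction on $\tau$, the map $f_*$ preserves piecewise polynomial classes.
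\smallskip

Call a model \emph{fine} if it is the barycentric subdivision of a model and has a polarization function, that is, a strictly concave piecewise linear function, positive if $m=0$. Fine models are cofinal. On a fine model each non-zero cone is determined by its rays and has a ray of its own rank, and the polarization functions generate the ring of piecewise polynomials.

For $0\ne x\in\tilde X_\sigma$ define $K_{\sigma,x}$ and regularity as before. Let $\langle\sigma x\rangle\subset X_\sigma^\vee\otimes\RR$ be the span of the $Q_\rho x$. Let $L_{\sigma,x}$ be the closure of
$$
\{c(x)=0,\ \ q(x,y)=1\text{ for all }y\in X_\sigma\text{ with }y\perp\langle\sigma x\rangle\}\subset O_\sigma .
$$
It has codimension $g-\dim\langle\sigma x\rangle$ in $V_\sigma$, and it equals $K_{\sigma,x}$ if the $Q_\rho x$ span. The next lemma is a version of the displacement rule of \cite{F-S}.

\begin{lemma}\label{move}
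Let $w\in X_\sigma^\vee$ lie outside $\langle\sigma x\rangle$. Then on $V_\sigma$ we have
$$[L_{\sigma,x}]=\sum i(\tau,x')\,[L_{\tau,x'}].$$
The sum is over the $\tau\supsetneq\sigma$ and the lifts $x'\in\tilde X_\tau$ of $x$ such that, modulo $\langle\sigma x\rangle$, the vectors $Q_\rho x'$ with $\rho\in\tau\setminus\sigma$ are independent and $w$ is a combination of them with positive coefficients. The number $i(\tau,x')$ is the index in its saturation of the lattice that they generate modulo $\langle\sigma x\rangle$.
\end{lemma}

\begin{proof}
For $s\in\CC^*$ replace the equations $q(x,y)=1$ by $q(x,y)=s^{\langle w,y\rangle}$. We close up this family in $V_\sigma\times\CC$ and compare the fibres over $1$ and $0$. Near $O_\tau$ the variety $B$ degenerates, and \eqref{zero} for $B$ shows that the family is the union, over the lifts $x'$, of the branches
$$
c(x')=0,\qquad q(x',y)=s^{\langle w,y\rangle}\quad(y\in X_\tau,\ y\perp\langle\sigma x\rangle).
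$$
Here $q(x',y)$ is a unit times $\prod z_\rho^{Q_\rho(x',y)}$, where the $z_\rho$ are equations of the $D_\rho$ with $\rho\in\tau\setminus\sigma$. Take orders of vanishing along a curve. We see that a branch can reach $O_\tau$ for $s\to1$ (resp.\ $s\to0$) only if $0$ (resp.\ $w$) is a positive combination of these $Q_\rho x'$ modulo $\langle\sigma x\rangle$. The limit points then lie in $L_{\tau,x'}$. This has the dimension of $L_{\sigma,x}$ if the vectors are independent modulo $\langle\sigma x\rangle$, and smaller dimension otherwise. So the fibre over $1$ is $L_{\sigma,x}$.

In the independent case the equations with $y\perp\langle\tau x'\rangle$ do not involve $s$ or the $z_\rho$, and together with $c(x')=0$ they cut out $L_{\tau,x'}$ transversally in $O_\tau$. The others form a monomial system in the $z_\rho$. It has $i(\tau,x')$ solutions, which all tend to $0$ with $s$.
\end{proof}

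By iteration, $L_{\sigma,x}$ is equivalent on $V_\sigma$ to a sum of cycles $K_{\tau,x'}$.

\section{The class of the zero section}

Let $e$ be the closure of the zero section, and let $\theta$ be the symmetric theta class that is trivial along the zero section. By \cite{D-M}, see also \cite{G-Z}, we have over $A_g$
\begin{equation}\label{DM}
[e]=\theta^g/g!,\qquad [\Xcal_g[N]]=N^{2g}[e].
\end{equation}
We also use the following result of Thompson \cite{T}, see \cite[\S2.3]{R}: the kernel of the map $\mathsf S_\sigma\otimes\QQ\to H^*(\Hom(\tilde X_\sigma,B),\QQ)$ of (P1) is the ideal generated by the $(x^2)^{h+1}$, where $h=\dim B$. We prove the first assertion of Theorem \ref{pp} by induction on $g$, the case $g=0$ being trivial.

\begin{lemma}\label{rel}
Suppose that this assertion holds in dimension $h$, and let $\sigma$ be a cone of rank $g-h$ in a model of $\Xcal_g^m$.

{\rm i)} For $x\neq 0$ and $\alpha=(-x^2/2)^h/h!$, some $\hat\alpha$ has class $[K_{\sigma,x}]$ on $V_\sigma$.

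{\rm ii)} If $\alpha\in\mathsf S_\sigma$ lies in the kernel above, some $\hat\alpha$ has class $0$ on $V_\sigma$.

\noindent
These $\hat\alpha$ can be taken $p$-integral for all $p$ outside a finite set that depends only on $g$, $\ell$ and $\deg\alpha$.
\end{lemma}

\begin{proof}
Fix a model of $\Xcal_h$ on which $e$ is transversal, and a piecewise polynomial $U$ representing $e$. On the zero cone $U$ is $\theta^h/h!$, as the degree on a fibre shows. Extend $\theta$ to a piecewise linear function $\Theta$ with $\Theta|_e=0$. Then $\Theta U$ has class $0$. Pull $U$ and $\Theta U$ back along $c(x)$ to a refinement of $V_\sigma$, and push them forward by (P2). This gives i), and ii) for the generators $(x^2)^{h+1}$ of the ideal. The only denominators come from $U$, from $\Theta$, and from writing a basis of the kernel in a given degree in terms of the generators.
\end{proof}

Let $S$ be a model of $\Xcal_g$. For a class $\beta$ on $S$ we define $[N]_*\beta$ by pulling back to a refinement on which multiplication by $N$ extends to a morphism to $S$, and pushing forward along that morphism.

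\begin{proposition}\label{contract}
Suppose that the first assertion of Theorem \ref{pp} holds in dimensions $<g$. Let $\beta\in CH^g(S)$ be supported on the boundary. Let $\mu\colon CH^g(S)\to\QQ$ be a linear form that kills $[K_{\sigma,x}]$ whenever $(\sigma,x)$ is regular and $x$ lifts $1\in\ZZ$. Then for almost all primes $p$ we have $\mu([p^k]_*\beta)\to0$ in $\QQ_p$ as $k\to\infty$.
\end{proposition}

\begin{proof}
We may assume that $\beta$ comes from $\beta_D\in CH^{g-1}(D)$ for one boundary divisor $D$. Choose a model $Y_0$ of $\Xcal_g^2$ with projections ${\rm pr}_1,{\rm pr}_2$ to $S$, on which the closure $\Gamma$ of the diagonal is transversal. By \eqref{zero} each $\Gamma\cap D_\rho$ is empty or a cycle $L_{\rho,x}$. By Lemmas \ref{move} and \ref{rel} each restriction $\Gamma|_{D_\rho}$ is therefore a piecewise polynomial. Take $p>2g$ so large that these are $p$-integral and that Lemma \ref{rel} applies in degrees $\le g+1$.

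Choose refinements $Y_k$ of $Y_0$ such that $[p]\times1$ extends to morphisms $Y_{k+1}\to Y_k$. Let $f_k\colon Y_k\to S$ extend $[p^k]\circ{\rm pr}_1$. For a cone $\tau$ of $Y_k$ with ${\rm pr}_2(V_\tau)\subset D$, and for $P$ of degree $g+1-\dim\tau$ on its star, put
$$
\mu_k(\tau,P)=\mu\bigl(f_{k*}(P\cdot{\rm pr}_2^*\beta_D\cap[V_\tau])\bigr).
$$
Let $\nu_d(k)$ be the maximum of $|\mu_k(\tau,P)|_p$ over $\dim\tau\ge d$ and $p$-integral $P$. It is finite, and $\nu_{g+2}(k)=0$. We have $[p^k]_*\beta=f_{k*}(\Gamma\cdot{\rm pr}_2^*\beta)$, and ${\rm pr}_2^*D$ is an integral sum of boundary divisors. Hence $|\mu([p^k]_*\beta)|_p\le\nu_1(k)$. We claim that
\begin{equation}\label{rec}
\nu_d(k+1)\le\max\bigl(p^{-1}\nu_d(k),\ p^{2g}\nu_{d+1}(k+1)\bigr).
\end{equation}
By descending induction on $d$ this gives $\nu_d(k)\to0$, as required.

Let the stratum $O_\tau$ of $Y_{k+1}$ map to the stratum $O_\sigma$ of $Y_k$. Let $r>0$ be their rank and $h=g-r$. If $u\in\tilde X_\tau$ lifts $(1,0)$ and $\Lambda$ is the preimage of $0\times\ZZ$, then
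$$
\tilde X_\tau=\Lambda\oplus\ZZ u,\qquad \tilde X_\sigma=\Lambda\oplus\ZZ pu .
$$
By (P1) it suffices to bound $\mu_{k+1}(\tau,\hat\alpha)$ for a monomial $\alpha$ and one $p$-integral choice of $\hat\alpha$. Let $j$ be the degree of $\alpha$ in $u$. If $j>2h$ then $\alpha$ vanishes in cohomology, since $H^j(B)=0$, and Lemma \ref{rel} ii) applies.

Let $j\le2h$. Then $p^j\alpha\in\mathsf S_\sigma$, so (P1) and (P3) give
$$
\mu_{k+1}(\tau,\hat\alpha)=p^{-j}\deg(V_\tau/V_\sigma)\,\mu_k(\sigma,\widehat{p^j\alpha})+\epsilon,
\qquad|\epsilon|_p\le p^{j}\nu_{d+1}(k+1).
$$
If the degree is not zero it equals $p^{2h+r-\kappa}$, where $\kappa$ is the rank of the vectors $Q_\rho(pu)$, $\rho\in\sigma$, in $X_\sigma^\vee/p$. Indeed, the abelian part contributes $p^{2h}$. The lattices of periods differ by the index $p^r$, and the lattices of the two cones by the index $p^\kappa$, so the tori contribute $p^{r-\kappa}$. This proves the bound unless $\dim\tau=\dim\sigma$, $j=2h$ and $\kappa=r$.

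In that case $\langle\tau u\rangle=X_\tau^\vee\otimes\RR$, so $\dim\tau\ge r$ and $\deg\alpha\le h+1$. Thus $\alpha$ is divisible by $(u^2)^h$, or it equals $(u^2)^{h-1}(uy)(uy')$. Polarizing the relation $(x^2)^{h+1}$ reduces the second case to the first. By Lemma \ref{rel} i) we may now choose $\hat\alpha$ with class supported on $K_{\tau,u}$. The image of $K_{\tau,u}$ in $S$ lies in a cycle $K_{\sigma',x}$ for which $x$ lifts $1$ and $\langle\sigma'x\rangle$ has dimension $r=r(\sigma')$. This cycle is irreducible of codimension $\dim\sigma'+h\ge g$, and $(\sigma',x)$ is regular if equality holds. So $\mu_{k+1}(\tau,\hat\alpha)=0$, and \eqref{rec} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pp}]
By (P2) we may assume that $e$ is transversal on $S$. Let $\Theta$ extend $\theta$. By \eqref{DM} the class $\beta=[e]-\Theta^g/g!$ is supported on the boundary. Let $\mu$ be a linear form that kills all piecewise polynomials. By induction and Lemma \ref{rel} it satisfies the hypothesis of Proposition \ref{contract}. Now $[p^k]_*[e]=[e]$, and $[p^k]_*\Theta^g$ is a piecewise polynomial by (P3). Hence $\mu([e])=\mu([p^k]_*\beta)$ for all $k$, and so $\mu([e])=0$. As $\mu$ was arbitrary, $[e]$ is a piecewise polynomial.

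The variety $e$ is a model of $A_g$, and near it $S$ is the universal semi-abelian scheme. So $[e]|_e=(-1)^g\lambda_g$. This gives the second assertion on one model, and by pull back and (P2) on all.
\end{proof}

\section{The Proof of Theorem (1.1)}

From now on $S$ is a model of $A_g$. By Theorem \ref{pp} and Lemma \ref{rel}, $\lambda_g$ and the classes $[K_{\sigma,x}]$ of codimension $g$ lie in the finite-dimensional space $R(S)$ of piecewise polynomial classes of degree $g$. We fix norms on all the spaces involved. The letter $C$ denotes positive constants that depend only on $S$ and on fixed auxiliary choices. We first construct the polynomials $\delta_\sigma$.

\begin{lemma}\label{bound}
Let $Q\in\tau^\circ$ and $\xi\in X_\tau\otimes\RR$.

{\rm i)} If $\sigma\subset\tau$ and $\xi$ minimizes $Q$ among the lifts of $x\in X_\sigma\otimes\RR$, then $|\xi|\le C|x|$.

{\rm ii)} If $v=Q\xi$ is a non-zero element of $X_\tau^\vee$, then $|\xi|\le C\langle v,\xi\rangle$.
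\end{lemma}

\begin{proof}
Write $Q=\sum a_jl_j^2$ with $a_j>0$ and rational linear forms $l_j$ that depend only on $\tau$. By Cramer's rule and the Cauchy--Binet formula, the minimizer of $Q$ on an affine subspace is a convex combination of those points of the subspace that are cut out by some of the equations $l_j=0$. In i) these points are fixed linear functions of $x$. In ii) the minimizer on $\{v=1\}$ is $\xi/\langle v,\xi\rangle$, and the points are of the form $y/\langle v,y\rangle$ with $y$ in a fixed finite subset of $X_\tau$.
\end{proof}

\begin{lemma}\label{asym}
Let $h=g-r(\sigma)$. There is a homogeneous polynomial $\delta_\sigma$ of degree $2h$ such that $[K_{\sigma,x}]=\delta_\sigma(x)+o(|x|^{2h})$ as $|x|\to\infty$.
\end{lemma}

\begin{proof}
Let $f$ be a concave homogeneous function with bounded slopes on a cone $\tau=\RR_{\ge0}^d$, and put $N(f)=\{b\in\RR^d:b\ge f\text{ on }\tau\}$. Define polynomials $[f^k]$ of degree $k$ by
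$$
\sum_k\frac{(-1)^k}{k!}[f^k](t)=t_1\cdots t_d\int_{N(f)}e^{-\langle b,t\rangle}db .
$$
The right side is the Laplace transform of $\partial_1\cdots\partial_d1_{N(f)}$, a distribution supported in any cube that contains the slopes. So $[f^k]$ is continuous under pointwise convergence with uniformly bounded slopes. If $f$ is rational and piecewise linear, $[f^k]$ is the push forward of $f^k$, by Brion's formula \cite{Br}. By continuity $[f^k]$ comes from a multilinear form on the space of differences of concave functions with bounded slopes.

On a fine model of $\Xcal_h$, write the $U$ of Lemma \ref{rel} as a combination of powers $\phi^h$ of polarization functions. Let $\phi_x$ be the pull back of $\phi$ under $c(x)$. Then $[K_{\sigma,x}]$ is the same combination of the $t_\sigma[\phi_x^h]$. Let $\tau\supset\sigma$, $X'=\ker(X_\tau\to X_\sigma)$ and $Q\in\tau^\circ$. Let $\xi$ be as in Lemma \ref{bound} i). The function $f_x(Q)=Q(\xi,\xi)$ is concave in $Q$ and quadratic in $x$.

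Choose a lift $x'\in X_\tau$ of $x$ with $|x'-\xi|\le C$. Then $\phi_x(Q)$ is the value of $\phi$ on the restriction of $Q$ to $X'\oplus\ZZ x'$. On $X'$ we have $Qx'=Q(x'-\xi)$. So the pair $(Q|_{X'},Qx'|_{X'})$ stays in a fixed rational polyhedral cone, which is covered by finitely many cones of the fan. Hence $\phi_x$ is given at $Q$ by
$$
a\,x'^2+x'y+b,
$$
where $a$ is a constant and $y\in X'\otimes\QQ$, $b\in\Sym^2X'\otimes\QQ$ lie in fixed finite sets. Thus $\phi_x$ has slopes $O(|x|^2)$ and $\phi_x(Q)=af_x(Q)+O(|Q|)$. It follows that $[\phi_x^h]=a^h[f_x^h]+o(|x|^{2h})$, and $[f_x^h]$ is a homogeneous polynomial of degree $2h$ in $x$.
\end{proof}

Let $E$ be an elliptic curve and $n\ge1$. Consider the pairs $(A,\varphi)$ where $\varphi\colon E\to A$ is a homomorphism that pulls the polarization back to degree $n$. They form a smooth variety, finite and unramified over $A_g$. Its push forward is a cycle of codimension $g$, whose closure in $S$ we call $Z_n(E)$.

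\begin{lemma}\label{Zn}
The cycle $Z_n(E)$ is transversal, and its class $Z_n$ does not depend on $E$. We have
$$
Z_n=\sum_{(\sigma,x)\ {\rm regular}}\ \ \sum_{v\in X_\sigma^\vee\cap\,\sigma x,\ \langle v,x\rangle=n}
\varepsilon(\sigma,x,v)\,J_\sigma(x)\,[K_{\sigma,x}]
$$
with integers $0\le\varepsilon\le C$ that vanish unless $|x|\le Cn$. If $v\in\sigma^\circ x$ then $\varepsilon=1$. Otherwise $\varepsilon=0$ unless $v\in\tau^\circ x$ for a face $\tau$ with $\dim\tau<r(\tau)$.
\end{lemma}

\begin{proof}
Let $E$ move in the Legendre family and close up the family of cycles. Along a curve $\varphi$ extends to the semi-abelian schemes \cite[I.2.7]{F-C}. Suppose that $E$ stays smooth while $A$ tends to a point of $O_\sigma$. The limit gives a map $E\to B$ of degree $n$ along which the extension splits. For fixed $E$ these are $(g-r)+r$ conditions on $O_\sigma$. This proves the first assertion.

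Now let $E=\CC^*/s^\ZZ$ with $s\to0$. Near $O_\sigma$ a homomorphism is a morphism of degeneration data, that is, a pair $x\in X_\sigma$, $v\in X_\sigma^\vee$ with
$$
c(x)=0,\qquad q(x,y)=s^{\langle v,y\rangle}\quad(y\in X_\sigma).
$$
Its degree is $\langle v,x\rangle$. The computation in Lemma \ref{move} shows that $Z_n=\sum i(\sigma,x)[L_{\sigma,x}]$. Here the sum is over the $(\sigma,x,v)$ with independent $Q_\rho x$, with $v\in\sigma^\circ x$ and with $\langle v,x\rangle=n$, and $i(\sigma,x)$ is the index of $\sum\ZZ Q_\rho x$ in its saturation.

The terms with $\dim\sigma=r(\sigma)$ are $J_\sigma(x)[K_{\sigma,x}]$. To the others we apply Lemma \ref{move} repeatedly. We end with regular pairs, and the indices multiply to $J$. A given triple $(\sigma,x,v)$ arises at most once for each chain of faces of $\sigma$, so $\varepsilon\le C$. Finally $|x|\le Cn$ at the start by Lemma \ref{bound} ii). At each step $Qx'\in X_\sigma^\vee\otimes\RR$ for some $Q\in\tau^\circ$, so $|x'|\le C|x|$ by Lemma \ref{bound} i).
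\end{proof}

Let $I$ denote the right side of the formula in Theorem \ref{main}.

\begin{proposition}\label{abel}
The integrals converge absolutely, and
$$I=\lim_{t\to0^+}t^{2g}\sum_{n\ge1}e^{-2\pi nt}Z_n.$$
\end{proposition}

\begin{proof}
By Lemma \ref{Zn} the contribution of $\sigma$ is the Riemann sum
$$
t^r\sum_{\xi=tx\in tX_\sigma}J_\sigma(\xi)\sum_v\varepsilon(\sigma,x,v)\,e^{-2\pi\langle v,\xi\rangle}\;t^{2h}[K_{\sigma,x}].
$$
The $v\in\sigma\xi$ with $\langle v,\xi\rangle\le M$ lie in a parallelepiped with edges $MQ_\rho\xi/Q_\rho(\xi,\xi)$. Since $|Q_\rho\xi|^2\le CQ_\rho(\xi,\xi)$, their number is at most $C\prod_\rho(1+M/|Q_\rho\xi|)$. Its product with $J_\sigma(\xi)$ is at most $C(M+|\xi|)^r$. Moreover $\varepsilon\neq0$ implies $|\xi|\le C\langle v,\xi\rangle$. With Lemma \ref{asym} this bounds the summand by $Ce^{-|\xi|/C}$, uniformly in $t$.

Where $J_\sigma\ne0$ the sum over $v$ converges locally uniformly. For fixed $v$ the set $\{\xi:v\in\sigma^\circ\xi\}$ is semi-algebraic. So is $\{\xi:v\in\tau^\circ\xi\}$, and it has positive codimension if $\dim\tau<r(\tau)$. Hence the summand, viewed as a step function, tends to $w_\sigma\delta_\sigma$ almost everywhere. We conclude by dominated convergence.
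\end{proof}

Since the $Z_n(E)$ are transversal, $I$ is compatible with pull back under refinements, and so is $\gamma=\lambda_g-I$. It therefore suffices to prove that $\gamma=0$ on one model. We take $S$ fine and equivariant under $\Sp_{2g}(\ZZ/\ell)$. Put $d_g=g(g+1)/2$. Let $F^r\subset R(S)\otimes\RR$ be the span of the classes $t_\sigma P$ with $r(\sigma)\ge r$.

We have $\gamma\in F^2$. Indeed, $\gamma$ is invariant, so modulo $F^2$ it is a multiple of $\sum D_\rho^g$, the sum being over the rays of rank $1$. Intersection with $\lambda_1^{d_{g-1}}$ kills all classes supported in rank $\ge2$. It does not kill this sum, because $-D_\rho|_{D_\rho}$ is ample on the fibres over $A_{g-1}$. It does kill $\gamma$, since $\gamma$ vanishes in rank $\le1$ by \eqref{EG} and the computation in Example \ref{ex}. In particular we may assume that $g\ge2$.

For a prime $p\equiv1\bmod\ell$ let $T_p=\pi_{1*}\pi_2^*/\deg\pi_1$ be the Hecke operator on the Chow groups of $S$. Here $\pi_1,\pi_2$ are maps from a suitable model of level $\ell p$, given by $A\mapsto A$ and $A\mapsto A/G$ with $G\subset A[p]$ a fixed Lagrangian subgroup. Since $\pi_1^*\EE\cong\pi_2^*\EE$, the operator commutes with multiplication by the $\lambda_i$. By (P3) it preserves the $F^r$.

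\begin{lemma}\label{inv}
We have $T_p\gamma=\gamma$.
\end{lemma}

\begin{proof}
A map $E\to A/G$ of degree $n$ is the same as a map $\varphi\colon E\to A$ of degree $pn$ with $\varphi(E[p])\subset G$. For a map of degree $pn$ the group $\varphi(E[p])$ is isotropic. If it has dimension $k$, it lies in $\prod_{i=1}^{g-k}(p^i+1)$ Lagrangians. For $k=2,1,0$ these numbers are proportional to
$$1,\qquad 1+p^{g-1},\qquad 1+(p+1)p^{g-1}+p^{2g-1}.$$
In these cases $\varphi$ factors through $0$, $1$ and $p+1$ quotients of $E$ of degree $p$, and it is divisible by $p$ only if $k=0$. With Lemma \ref{Zn} we get
$$
(p^{g-1}+1)(p^g+1)\,T_pZ_n=Z_{pn}+(p^g+p^{g-1})Z_n+p^{2g-1}Z_{n/p},
$$
where $Z_{n/p}=0$ if $p\nmid n$.

Apply $\lim t^{2g}\sum_ne^{-2\pi nt}$ to this. The last term gives $p^{-1}I$. For the first, note that the proof of Proposition \ref{abel} also works with $x$ and $v$ in fixed classes modulo $p$. By homogeneity the $v$ divisible by $p$ contribute $p^{-2g}I$ to $I$. For the other $v$ the condition $p\mid\langle v,x\rangle$ has density $1/p$. So the first term gives
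$$
p^{2g}\bigl(p^{-2g}+p^{-1}(1-p^{-2g})\bigr)I=(1+p^{2g-1}-p^{-1})I .
$$
The total is $(p^{g-1}+1)(p^g+1)I$. Hence $T_pI=I$.
\end{proof}

It remains to show that $T_p$ tends to $0$ on $F^r/F^{r+1}$ for $r\ge2$. This quotient is spanned by the classes $D_\rho\phi_2\cdots\phi_g$ with $r(\rho)=r$ and polarization functions $\phi_i$. Fix such a class and an ample class $H$. Choose $a$ such that the $M_i=a\lambda_1-\phi_i$ are ample \cite[V.5]{F-C}, and such that modular forms of weight $a$ cut out the image of $D_\rho$ in the Satake compactification.

\begin{lemma}\label{decay}
We have $T_p(D_\rho M_2\cdots M_g)\cdot H^{d_g-g}\to0$ as $p\to\infty$.
\end{lemma}

\begin{proof}
Resolve the base locus of these modular forms by blowing up in the boundary, and modify the Hecke correspondences accordingly. Then $a\lambda_1=M_1+\phi_1$, where $M_1$ is free and $\phi_1$ is an effective divisor whose support lies in rank $\ge2$ and contains the preimage of $D_\rho$. Put
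$$
W=(a\lambda_1)^g-M_1\cdots M_g=\sum_{j=1}^g(a\lambda_1)^{j-1}\phi_jM_{j+1}\cdots M_g .
$$
All terms stay effective under pull back. So it suffices to prove that $\limsup T_pW\cdot H^{d_g-g}\le0$.

Polynomials in the $\lambda_i$ of degree $>d_{g-s}$ vanish on closed strata of rank $s$, since they come from a model of $A_{g-s}$. Hence $W\cdot\Pi=0$ for every polynomial $\Pi$ in the $\lambda_i$ of degree $d_g-g=d_{g-1}$.

Represent $M_1\cdots M_g$ and $H^{d_g-g}$ by products $\omega$ and $\eta$ of smooth semi-positive $(1,1)$-forms. By Mumford \cite{M}, polynomials in the Chern forms of the Hodge metric are integrable and represent the corresponding polynomials in the $\lambda_i$ as currents. They are all the invariant forms on Siegel space, and they satisfy Poincar\'e duality. View $\omega$ and $\eta$ as vector-valued functions on $\Gamma(\ell)\backslash\Sp_{2g}(\RR)$. They are integrable, since the norm of a positive form is bounded by its trace. The mean of $\omega$ is an invariant form that has the same integral as $\omega$ against every $\Pi$. It is therefore the Chern form of $(a\lambda_1)^g$.

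By \cite[Thm.~1.1]{COU} the Hecke operators of non-integral elements of $\Sp_{2g}(\ZZ[1/p])$ have norms tending to $0$, as $p\to\infty$, on the $L^2$-functions of mean zero. The operator $T_p^*T_p$ is an average of these, apart from a term whose weight tends to $0$. So $T_p$ tends to the mean on $L^2$. Apply this to compactly supported truncations of $\omega$ and $\eta$. By positivity we obtain
$$
\liminf_{p\to\infty}\int T_p\omega\wedge\eta\ \ge\ (a\lambda_1)^g\cdot H^{d_g-g},
$$
which is the required inequality.
\end{proof}

We must pass from degrees to Chow classes. Let $\tau$ be a cone of rank $r$ in the model of level $\ell p$, and let $\phi=\pi_2^*\phi_i$. On a maximal cone of rank $r$ containing $\tau$, the function $\phi$ is given by some $b\in\Sym^2X_\tau\otimes\QQ$. By concavity $b\ge\phi\ge0$ on all positive forms on $X_\tau$. So $b$ is positive semi-definite, and
$$
-t_\tau\phi=-t_\tau\hat b+\sum c_{\tau'}t_{\tau'},\qquad c_{\tau'}\ge0,
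$$
modulo terms of rank $>r$. We apply this $g-1$ times, starting from the effective divisor $\pi_2^*D_\rho$, and push forward by (P3). This gives
\begin{equation}\label{pos}
(-1)^{g-1}T_p(D_\rho\phi_2\cdots\phi_g)\equiv\sum_{r(\sigma)=r}t_\sigma\hat\alpha_{\sigma,p}\pmod{F^{r+1}},
\end{equation}
where the class of $\alpha_{\sigma,p}$ on $\Hom(X_\sigma,B)$ is a non-negative combination of products of nef divisors. By Lemma \ref{rel} ii) this cohomology class determines $t_\sigma\hat\alpha_{\sigma,p}$ modulo $F^{r+1}$.

Intersect \eqref{pos} with $\lambda_1^{d_{g-r}}$ and the complementary power of $H$. On the left we may replace each $-\phi_i$ by $M_i$, so the result tends to $0$ by Lemma \ref{decay}. On the right we get fixed positive multiples of the degrees of the $\alpha_{\sigma,p}$ on the fibres of $V_\sigma$ over $A_{g-r}$. Such a fibre is a smooth projective toric bundle over an abelian variety isogenous to $\Hom(X_\sigma,B)$, and the cohomology of the latter injects into that of the fibre. The norm of a pseudo-effective cohomology class is bounded by a constant times its degree. So the cohomology classes of the $\alpha_{\sigma,p}$ tend to $0$.

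Thus $T_p\to0$ on $F^r/F^{r+1}$ for every $r\ge2$. Since $\gamma\in F^2$ is fixed by all the $T_p$ and $F^{g+1}=0$, we find $\gamma=0$. Theorem \ref{main} is proved.

\section{Effective cycles}

Theorem \ref{main} exhibits $\lambda_g$ as a limit of effective classes. To obtain a finite sum we need one more relation.

\begin{proposition}\label{scale}
Let $(\sigma,x)$ be regular, $h=g-r(\sigma)$ and $N\ge1$. Then $[K_{\sigma,Nx}]-N^{2h}[K_{\sigma,x}]$ is a linear combination of classes $[K_{\sigma',y}]$ with $(\sigma',y)$ regular and $r(\sigma')>r(\sigma)$.
\end{proposition}

\begin{proof}
We may assume that $h>0$. Take a model of $\Xcal_h$ on which the closure of $\Xcal_h[N]$ is transversal. By \cite[\S4]{A-K} we may refine it so that $c(x)$ extends to an equidimensional, hence flat, map from a toroidal modification $V'$ of $V_\sigma$. The class
$$z=[\overline{\Xcal_h[N]}]-N^{2h}[e]$$
is supported on the boundary by \eqref{DM}, and $[p^k]_*z=z$ for $p\nmid N$. By Proposition \ref{contract} it is a combination of classes $[K_{\tau,y}]$ with $(\tau,y)$ regular and $y$ lifting $1$.

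Pull this relation back to $V'$ and push it down to $V_\sigma$. The class $z$ gives the class in the statement. The cycle $K_{\tau,y}$ pulls back to a combination of the loci $c(y)=0$ in strata of $V'$ of codimension $\dim\tau$. Such a locus is either contracted or maps birationally to some $K_{\sigma',y}$, where $y$ lifts $x$ and $\dim\sigma'=\dim\sigma+\dim\tau$. There is an exact sequence $0\to X_\tau\to X_{\sigma'}\to X_\sigma\to0$, for which the matrix $(Q_\rho y)_{\rho\in\sigma'}$ is block triangular. Its diagonal blocks are invertible because $(\sigma,x)$ and $(\tau,y)$ are regular. So $(\sigma',y)$ is regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eff}]
We use a separation argument; compare the treatment of Heegner divisors in \cite{B-M}. Let $\mathcal C$ be the convex cone generated by the $[K_{\sigma,x}]$ with $(\sigma,x)$ regular, and let $\mathcal W$ be its real span, which has finite dimension. If $J_\sigma(\xi)\ne0$ then $\delta_\sigma(\xi)$ lies in the closure of $\mathcal C$, by Lemma \ref{asym}. By Theorem \ref{main} so does $\lambda_g$.

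Let $\mu$ be a linear form on $\mathcal W$ with $\mu\ge0$ on $\mathcal C$ and $\mu(\lambda_g)=0$. If $(\sigma,x)$ is regular, the open cone $\sigma^\circ x$ contains a lattice point, so $w_\sigma>0$ near $x$. Theorem \ref{main} then forces $\mu(\delta_\sigma(x))=0$. By Proposition \ref{scale} and descending induction on the rank we get
$$
\mu([K_{\sigma,x}])=\lim_{N\to\infty}N^{-2h}\mu([K_{\sigma,Nx}])=\mu(\delta_\sigma(x))=0 .
$$
So $\mu=0$. Hence $\lambda_g$ lies in the interior of $\mathcal C$ in $\mathcal W$, and it is a finite non-negative combination of the generators. All these classes are rational, so the coefficients can be taken rational.

Every toroidal compactification of $\Acal_g\otimes\CC$ is dominated by a model, and pushing forward gives the second assertion over $\CC$. The cycles $K_{\sigma,x}$ are defined over a number field, and rational Chow groups inject under field extensions. So after taking a trace the assertion holds over $\QQ$. The compactification, its boundary and $\EE$ are defined over $\ZZ$. Specialization modulo a prime commutes with Chern classes and takes effective boundary cycles to effective boundary cycles. This proves the assertion over every prime field, hence over every field.
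\end{proof}

\end{document}
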